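# Strategy-robust pricing at square-root regret, via near-optimal private online learning

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller who learns prices from returning buyers can resist manipulation by making the whole price sequence insensitive to any one bid. For large policy classes, and under bandit feedback, all known methods pay for this stability with a regret term polynomial in the horizon $T$. We show that a polylogarithmic term suffices. Against oblivious adversaries, we give $\varepsilon$-differentially private algorithms with regret $\tilde O(\sqrt T+1/\varepsilon)$ for $d$ experts and $\tilde O(\sqrt{KT}+K/\varepsilon)$ for $K$-armed bandits, where $\tilde O$ hides logarithms of $d$, $K$ and $T$. Both bounds are optimal up to these logarithms. For buyers with patience $k$ and finitely many possible values, we obtain contextual pricing with regret $\tilde O(\sqrt{kT})$ at every Nash equilibrium. We also prove matching lower bounds.

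## 1. Introduction

Huh and Kandasamy [HK25] ask for pricing algorithms whose regret is small at *every* Nash equilibrium of the buyers. The difficulty is that buyers react to prices, so one bid can change everybody's later behavior. The general remedy is to make the entire price sequence stable, either by discarding most of the data [HK25] or by differential privacy [LHW18]. Both have been expensive. By contrast, square-root regret was known for large classes if truthfulness need only be *one* of the equilibria [HK24].

We determine the cost of stability up to logarithmic factors and use it to close this gap.

### 1.1 Private online learning

Gain vectors $g_1,\dots,g_T$ with entries in $[0,1]$ are fixed in advance. In round $t$ the learner picks an action $a_t$. It then sees all of $g_t$ (*experts*) or only $g_t(a_t)$ (*bandits*). Writing $G_t=\sum_{s\le t}g_s$, its regret is
$$\max_aG_T(a)-\mathbb E\sum_tg_t(a_t).$$
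The learner is *$\varepsilon$-private* if changing one vector $g_t$ changes the probability of every action sequence by a factor of at most $e^\varepsilon$. Throughout, $d,K,T\ge2$ and $0<\varepsilon\le1$.

**Theorem 1 (experts).** For $d$ experts there is a polynomial-time $\varepsilon$-private algorithm with regret
$$O\Big(\sqrt{T\log(dT)\log T}+\frac{\log^7(dT)}{\varepsilon}\Big).$$

**Theorem 2 (bandits).** For $K$ arms there is a polynomial-time $\varepsilon$-private algorithm with regret
$$O\Big(\sqrt{KT\log K\log T}+\frac{K\log^3T}{\varepsilon}\Big).$$

The table compares these with the best previous bounds I know of, omitting logarithms.

| Problem | Previous bound | This paper |
|---|---|---|
| Experts, $\varepsilon$-private | $\sqrt T+d/\varepsilon$ [AS17], or $\sqrt{T/\varepsilon}$ [LY26] | $\sqrt T+1/\varepsilon$ |
| Experts, weaker $(\varepsilon,\delta)$-privacy | $\sqrt T+\sqrt d/\varepsilon$ [AS17], or $\sqrt T+T^{1/3}/\varepsilon^{2/3}$ [AKLT24] | $\sqrt T+1/\varepsilon$ |
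| Bandits, $\varepsilon$-private | $\sqrt{KT/\varepsilon}$ [ART25] | $\sqrt{KT}+K/\varepsilon$ |

The known lower bounds for $\varepsilon$-privacy, capped at $T$, are $\Omega(\sqrt{T\log d}+\log d/\varepsilon)$ for experts (see [AFKT23a]) and $\Omega(\sqrt{KT}+K/\varepsilon)$ for bandits [AB22]. Both theorems are therefore optimal up to polylogarithmic factors.

The $T^{1/3}$ term had been shown unavoidable for a natural family of algorithms that switch rarely [AKLT24]. Theorem 1 cannot be extended to adaptively chosen gains [AFKT23a].

### 1.2 Pricing against strategic buyers

Values lie in $\Theta=\{0,1/K,\dots,1\}$. The environment fixes in advance, possibly at random, a buyer $i_t$, a context $x_t$, a value $\theta_t\in\Theta$ and a weight $\omega_t\in(0,1]$ for each round. If $p_t$ is the price, buyer $i$ maximizes the expectation of
$$\sum_{t:\,i_t=i}\omega_t(\theta_t-p_t)\,\mathbf 1[\text{sale in round }t].$$

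For an integer $k\ge1$, buyers have *patience $k$* if, for every $t$,
$$\sum_{s>t:\,i_s=i_t}\omega_s\le k\,\omega_t .$$
This covers discounting by a factor $\gamma$ as in [HK25], with $k=\lceil\gamma/(1-\gamma)\rceil$. It also covers buyers who do not discount at all and return at most $k$ times, however far apart.

The seller knows $k,K,T$ but does not see identities. A buyer knows her current value and may know anything else about the environment. She sees all past prices and policies, but not the actions of other buyers.

We consider two formats.

- **Sealed bids**, as in [HK25]. The seller secretly picks a policy $\pi_t$ mapping contexts to nonnegative prices. The context is revealed and the buyer bids $b_t\in\Theta$. She buys at $p_t=\pi_t(x_t)$ if $b_t\ge p_t$. The benchmark is the best policy in a given class $\Pi$.
- **Posted prices.** The seller announces $p_t\ge0$ and sees only whether it is accepted. The benchmark is the best fixed price.

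Regret is the expected difference between the benchmark's revenue on the true values and the seller's revenue. A buyer is *truthful* if she bids $\theta_t$, or accepts exactly when $p_t\le\theta_t$.

**Theorem 3.** In each case below there is a seller for which truthfulness is a dominant strategy and every Nash equilibrium is almost surely truthful. Its regret at every Nash equilibrium is:

(a) $O\big(K\sqrt{kT}\,\log^{3.5}(|\Pi|T)\big)$ with sealed bids and any finite class $\Pi$;

(b) $O\big(\sqrt{kKT}\,\log^3T\big)$ with posted prices, if $T\ge kK^3$.

**Theorem 4.** Let $K$ be a multiple of 4. The following hold in both formats, without contexts, against the best fixed price.

(a) If $k\le T$, there is a random environment of patience $k$ in which every seller has regret $\Omega(\sqrt{kT})$ at every equilibrium. This holds even against the two prices $1/2$ and $1$.

(b) Let $T\ge kK^3$. If a seller makes truthfulness a Nash equilibrium in every environment of patience $k$, then its worst-case regret under truthful play is $\Omega(\sqrt{kKT})$.

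Thus, for a fixed value set, guaranteeing all equilibria costs only logarithmic factors more than guaranteeing one. Theorem 3(b) is optimal among truthful sellers in all three parameters, even among sellers who see full bids.

**Comparison with earlier pricing results.** For fixed $k,K$ and large $\Pi$, the sparse updates of [HK25] lead to regret $\tilde O(T^{2/3})$. Using the learner of [AKLT24] instead would lead to $\tilde O(T^{3/5})$. For posted prices, the learner of [ART25] would lead to $\tilde O(T^{2/3})$.

**Scope.** Theorem 3 needs an oblivious environment and discrete values. Discrete types are also assumed in [HK24]. For real values, [LHW18] obtain $\tilde O(T^{3/4})$ without contexts, and the bound of [HK25] optimizes to $\tilde O(T^{6/7})$ for affine policies. I do not improve those two bounds here. However, Theorem 4(b) with $K\approx(T/k)^{1/3}$ shows that exactly truthful sellers have regret $\Omega(k^{1/3}T^{2/3})$ for real values. Such sellers therefore need some restriction on values to reach square-root regret.

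### 1.3 Ideas

For experts, we build online a pool of only polylogarithmically many experts. It has the property that some path switching among its members nearly matches the best expert, even after paying for each switch. Because the pool is small, we can publish noisy running totals for all its members. After that, switching among them costs no further privacy.

For bandits, each arm is probed at a rate inversely proportional to its distance from the leader, and its noise is scaled to that distance. Changing the scale has a cost, and we design a potential that drops enough at each change to pay it.

Several ingredients have precedents:

- Small pools appear in memory-bounded learning [PZ23], and nested samples in skip lists [P90].
- Threshold tests are used for private experts in [AFKT23b].
- Our offsets in Section 3.2 play the role of Fixed-Share [HW98].
- Averaging a potential over identically distributed counter noise follows [AS17].
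- Inverse-gap sampling is from [AL99], and negative regret from rescaling appears in [ALNS17].
- Combining privacy with a penalty for lying is from [NST12, LHW18].

## 2. Tools

For $S\in\mathbb R^n$ and $\eta>0$, let $\Phi(S)=\eta^{-1}\log\sum_ae^{\eta S_a}$. Then $0\le\Phi(S)-\max S\le(\log n)/\eta$. The gradient of $\Phi$ is the probability vector $p_a(S)=e^{-\eta(\Phi(S)-S_a)}$.

**Threshold tests** (AboveThreshold, [DR14, §3.6]). A test has a threshold $h$ and receives at most $n$ queries. Each query changes by at most 2 when one gain vector changes. The test answers "below" until it first answers "above", and then halts. It is $\varepsilon_0$-private. With probability at least $1-\beta$, every query answered "above" is at least $h-\alpha$, and every query answered "below" is at most $h+\alpha$, where $\alpha=16\log(2n/\beta)/\varepsilon_0$.

**Counters** [DNPR10, CSS11, AS17]. Let $\ell=\lceil\log_2T\rceil+1$. A counter reads at most $T$ numbers in $[0,1]$ and adds Laplace noise of scale $\ell/\varepsilon_0$ to the sum of each dyadic block. It assembles each prefix sum from at most $\ell$ blocks, and pads with fresh noise so that there are exactly $\ell$ noise terms.

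The counter is $\varepsilon_0$-private. At each time $t\ge0$ it releases the true prefix sum plus a noise value $Z_t$. The sequence $(Z_t)$ is independent of the input, and **all the $Z_t$ have the same symmetric law**. Since $\mathbb Ee^{\varepsilon_0Z_t/(2\ell)}=(4/3)^\ell$,
$$\Pr\big[|Z_t|>2\ell(\ell+\log(2/\beta))/\varepsilon_0\big]\le\beta .\tag{1}$$

**Composition.** We interleave such mechanisms, each with independent noise, and choose their inputs using earlier releases. Once the complete record of releases is fixed, all these choices are fixed. The probability or density of the record is then a product with one factor per mechanism. So the total privacy loss is at most the sum of the parameters of those mechanisms whose inputs change.

**Clipping.** Suppose all noise values lie in $[-\nu,\nu]$ with probability at least $1-1/T$. When bounding regret, we may clip each value to this interval, which changes the expected gain by at most 1. Clipping preserves symmetry, independence between mechanisms, and equality of laws.

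## 3. Proof of Theorem 1

Let $L=\log(dT)$. We may assume $L\le T$, since otherwise the bound is trivial. Set
$$m=\lceil\log_2(dT^2)\rceil,\qquad J=10m+4,\qquad M=\lceil\log_2(mJT^2)\rceil,$$
$$N=1+mJM\lceil\log_2T\rceil=O(L^4),\qquad \kappa=\sqrt{T\log T/L}+CNL^2/\varepsilon,$$
where $C$ is a sufficiently large absolute constant.

### 3.1 A small pool suffices

A *pool* is a growing set of experts that contains expert 1 at time 0. An expert added at time $t$, meaning just after round $t$, is available in all later rounds. A *path* chooses an available expert in each round. Its value is its total gain minus $\kappa$ times its number of switches.

Let $V_Q(t)$ be the best value of a path in pool $Q$ over rounds $1,\dots,t$. It is nondecreasing, has $V_Q(0)=0$, and is computable by dynamic programming.

**Lemma 5.** There is an $\varepsilon/2$-private online procedure that builds a pool $Q$ of at most $N$ experts such that, with probability at least $1-3/T$,
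$$V_Q(T)\ge\max_xG_T(x)-J\kappa .$$

*Proof.* We run stages $n=1,\dots,\lceil\log_2T\rceil$ simultaneously. Each stage enlarges the growing pool produced by the previous one, and the first stage starts from the pool $\{1\}$. No stage looks at later stages. Stage $n$ uses the step size
$$r=\max\{2^{1-n}T/J,\ \kappa\}.$$

**One stage.** Let $P$ be the input pool and $Q\supseteq P$ the output pool. Put
$$f_t(x)=G_t(x)-V_P(t).$$
At the start, draw sets $[d]=X_0\supseteq X_1\supseteq\dots\supseteq X_m$. Each member of $X_i$ is kept in $X_{i+1}$ independently with probability $1/2$.

For each $0\le i<m$ and $1\le j\le J$, run a *detector* $(i,j)$ as follows. After each round $t$, it goes through the members $x\in X_i$ that it has not yet reported. It submits each $f_t(x)$ to a threshold test with threshold $(j-\frac12)r$ and parameter $\varepsilon/(2N)$. On the answer "above", it reports $x$, adds $x$ to $Q$, and starts a fresh test. It stops permanently after $M$ reports.

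There are fewer than $N$ tests over all stages. Given $P$, changing one gain vector changes each query by at most 2. This proves the claims about size and privacy.

**Good events.** For $0\le j\le J$, let $\tau_j(x)$ be the first $t\ge0$ with $f_t(x)\ge jr$, or $\infty$ if there is none. These times are determined by the gains and $P$, so they are independent of this stage's sets $X_i$. Consider the following events.

1. $X_m$ is empty.
2. For each $i<m$ and $j<J$, order $X_i$ by $\tau_j$, breaking ties by index. If $|X_i|\ge M$, then one of its first $M$ members lies in $X_{i+1}$.
3. Every threshold test has error less than $\kappa/2$.

In each stage, event 1 fails with probability at most $d2^{-m}\le T^{-2}$. Event 2 fails with probability at most $mJ2^{-M}\le T^{-2}$. With $\beta=1/(NT)$, each test has $\alpha=O(NL/\varepsilon)<\kappa/2$. So all three events hold in all stages with probability at least $1-3/T$. Assume that they do.

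We use them through the following fact.

> **(★)** Let $x\in X_i$ and $1\le j\le J$, with $\tau_j(x)<\infty$. If $x$ is not in $Q$ at time $\tau_j(x)$, then some $y\in X_{i+1}$ has $\tau_{j-1}(y)\le\tau_j(x)$.

Indeed, detector $(i,j)$ would have reported $x$ by time $\tau_j(x)$ unless it had stopped. So it has reported $M$ distinct members of $X_i$ by that time. By event 3, each of them had reached level $(j-1)r$. Event 2 then supplies $y$.

**The improvement over $P$.** Let $b(t)=V_Q(t)-V_P(t)\ge0$. For $s\le t$, we have
$$b(t)\ge b(s)-r,\tag{2}$$
$$b(t)\ge b(s)+f_t(x)-f_s(x)-r\qquad\text{if $x$ is in $Q$ at time $s$.}\tag{3}$$

For (2), take an optimal $P$-path up to time $t$. Its first $s$ rounds have value at most $V_P(s)$, so the rest has value at least $V_P(t)-V_P(s)$. Append that rest to an optimal $Q$-path up to time $s$, paying at most $\kappa\le r$ for the switch. For (3), append the constant path on $x$ instead.

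**Claim.** If $x\in X_i$, $0\le j\le J$ and $\tau_j(x)<\infty$, then
$$b(\tau_j(x))\ge\big(j-5(m-i)\big)r .$$

We use downward induction on $i$. The case $i=m$ is vacuous. Let $i<m$ and put $c=5(m-i-1)$. Let $u$ be the largest index in $\{1,\dots,j\}$ such that $x$ is not in $Q$ at time $\tau_u(x)$, and let $u=0$ if there is none. Then
$$b(t)\ge(u-2-c)r\qquad\text{for all }t\ge\tau_u(x).\tag{4}$$
For $u=0$ this holds because $b\ge0$. For $u\ge1$ it follows from (★), the induction hypothesis for $y$ at level $u-1$, and (2).

If $u=j$, then (4) proves the claim. Otherwise $x$ is in $Q$ at time $s=\tau_{u+1}(x)$. Since $f_t(x)$ rises by at most $1\le r$ per round, $f_s(x)\le(u+2)r$. By (3) and (4),
$$b(\tau_j(x))\ge(u-2-c)r+jr-(u+2)r-r=(j-5-c)r .$$
This proves the claim.

**Each stage halves the deficit bound.** Let $x$ be the best expert, and suppose $f_T(x)\le Jr$. If $f_T(x)\ge0$, apply the claim with $i=0$ and $j=\lfloor f_T(x)/r\rfloor$, and then apply (2). This gives
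$$G_T(x)-V_Q(T)=f_T(x)-b(T)\le(5m+2)r=Jr/2 .$$
The same bound is immediate if $f_T(x)<0$.

The initial deficit is at most $T$. By induction, the deficit after stage $n$ is at most $\max\{2^{-n}T,J\kappa\}$. After the last stage it is at most $J\kappa$. ∎

### 3.2 Following the best path privately

**Lemma 6.** For any fixed pool $Q$ of at most $N$ experts, revealed online, there is an $\varepsilon/2$-private algorithm with expected gain at least
$$V_Q(T)-\kappa-\frac{T\log(NT)}{2\kappa}-1 .$$

*Proof.* Use $N$ slots. Each pool member takes an unused slot when it arrives, and an unused slot plays expert 1. Let $h_t$ be the vector of slot gains and let $H_t=\sum_{s\le t}h_s$. Every path in $Q$ gives a path of slots with the same value.

Run two counters per slot, each with parameter $\varepsilon/(4N)$. They release $H_t+Z_t$ and $\tilde H_t=H_t+Z'_t$. Define offsets by $o_0=0$ and
$$o_t(a)=\max\Big\{o_{t-1}(a),\ \max_c\big(\tilde H_t(c)+o_{t-1}(c)\big)-\tilde H_t(a)-\kappa/2\Big\}.$$
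Put $\eta=4\log(NT)/\kappa$. In round $t$, draw a slot from $\nabla\Phi(H_{t-1}+Z_{t-1}+o_{t-1})$. This uses only the releases, so it is $\varepsilon/2$-private.

By (1), we may clip all noise at some $\nu=O(NL^2/\varepsilon)$, and $\nu\le\kappa/16$ for large $C$. Condition on $Z'$, which fixes the offsets. Define
$$S_t=H_t+o_t,\qquad S_t^-=S_{t-1}+h_t,\qquad\mu_t=\max S_t^- .$$
Then
$$S_t(a)=\max\{S_t^-(a),\ \mu_t-\kappa/2+e_{t,a}\}\qquad\text{with }|e_{t,a}|\le\kappa/8 .$$
This has two consequences.

First, $S_t(a)\ge S^-_t(c)-\kappa\mathbf 1[a\ne c]$ for all slots $a,c$. By induction, $S_t^-(a)$ is at least the value of every path that ends at $a$ in round $t$. Hence $\max S_T\ge V_Q(T)$.

Second, any coordinate that is raised ends at most at $\mu_t-3\kappa/8$. So for $\|z\|_\infty\le\nu$,
$$\Phi(S_t+z)-\Phi(S_t^-+z)\le\eta^{-1}\log\big(1+Ne^{-\eta\kappa/4}\big)\le\frac1{\eta T}.\tag{5}$$

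Let $\bar\Phi(S)=\mathbb E\,\Phi(S+Z_0)$. Hoeffding's lemma gives $\Phi(S+h)-\Phi(S)\le\langle\nabla\Phi(S),h\rangle+\eta/8$ for $h\in[0,1]^N$. The vector $Z_{t-1}$ has the law of $Z_0$ and is independent of $Z'$. Together with (5), this shows that the expected gain in round $t$ is at least
$$\bar\Phi(S_t)-\bar\Phi(S_{t-1})-\frac\eta8-\frac1{\eta T}.$$
Summing over $t$, the expected gain is at least
$$V_Q(T)-2\nu-\frac{1+\log N}{\eta}-\frac{\eta T}8\ \ge\ V_Q(T)-\kappa-\frac{\eta T}8 .$$
Undoing the clipping costs at most 1. ∎

Now run Lemmas 5 and 6 together. The combination is $\varepsilon$-private. The pool does not depend on the randomness used in Lemma 6, so we may condition on it. The regret is at most
$$(J+1)\kappa+\frac{T\log(NT)}{2\kappa}+4 .$$
Since $J=O(L)$ and $\log(NT)=O(\log T)$, this is $O(\sqrt{TL\log T}+L^7/\varepsilon)$. Theorem 1 follows. ∎

## 4. Proof of Theorem 2

We may assume $K\le T$. With $C$ a sufficiently large constant, set
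$$\nu=\frac{C\log^2T}{\varepsilon},\qquad\kappa=\sqrt{\frac{KT\log K}{\log T}}+1000K\nu,\qquad B=\frac{\kappa}{10K},\qquad\eta=\frac{100\log K}{\kappa}.$$
Then $1\le\nu\le B/100$, $\ 10K\eta\le1$, and $\Phi(S)-\max S\le\kappa/100$.

### 4.1 The algorithm

Each arm $a$ has a *scale* $D_a\in\{\kappa,2\kappa,4\kappa,\dots\}$, initially $\kappa$. Its *probe rate* is $w_a=B/D_a\le1/(10K)$. An *epoch* of an arm is a maximal period during which its scale is constant.

The *score* of arm $a$ is $S_a=\beta_a+Y_a/w_a$. Here $\beta_a$ is a public number, initially 0, and $Y_a$ is the total gain from probes of $a$ in its current epoch. Two counters, each with parameter $\varepsilon/3$ and started afresh in every epoch, release $Y_a+Z_a$ and $Y_a+Z'_a$. They give two noisy scores,
$$\hat S_a=S_a+Z_a/w_a,\qquad\tilde S_a=S_a+Z_a'/w_a .$$

Define $\phi$ by $\phi(0)=0$, with $\phi'=-10$ on $(-\infty,3]$, $\phi'=-1$ on $[3.5,\infty)$, and $\phi'$ linear in between. Thus $0\le\phi''\le18$ almost everywhere. Put $\Delta_a(S)=\Phi(S)-S_a\ge0$ and
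$$\Psi_D(S)=\Phi(S)+B\sum_a\Big[\phi\big(\Delta_a(S)/D_a\big)-6\log_2(D_a/\kappa)\Big].$$
Let $u_a=-w_a\phi'(\Delta_a/D_a)\in[w_a,10w_a]$. Differentiating gives
$$\nabla\Psi_D=\Big(1-\sum_au_a\Big)p+u .\tag{6}$$
Since $\sum_au_a\le1$, this is a probability vector, and it dominates $w$.

Each round has two steps.

1. **Play.** Let $q=\nabla\Psi_D(\hat S)$. With probability $w_a$ for each $a$, *probe* arm $a$: play it and feed the gain to its counters. With the remaining probability, play an arm drawn in proportion to $q-w$ and discard the gain. All counters of unprobed arms receive 0. Overall, arm $a$ is played with probability $q_a$.
2. **Rescale.** Using the updated releases, compute $\tilde z_a=(\max\tilde S-\tilde S_a)/D_a$ for all arms. Double $D_a$ if $\tilde z_a\ge8$. Halve it if $\tilde z_a\le1$ and $D_a>\kappa$. In either case, release $Y_a+\xi$ with fresh Laplace noise $\xi$ of scale $3/\varepsilon$. Add $(Y_a+\xi)/w_a$ to $\beta_a$, using the old $w_a$, and start a new epoch.

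**Privacy.** Fix the record of probes and releases. Changing $g_t$ changes at most one entry, in one epoch of one arm. That entry feeds two counters and one Laplace release. All decisions depend only on the record, so the algorithm is $\varepsilon$-private.

There are $\mathrm{poly}(T)$ possible noise values. By (1), we may clip all of them at $\nu$ for the rest of the proof.

### 4.2 Scales track gaps

Let $z_a(S)=(\max S-S_a)/D_a$. We show that at the start of every round,
$$z_a(S)\le8.1\ \text{ for all }a,\qquad z_a(S)\ge0.9\ \text{ whenever }D_a>\kappa .\tag{7}$$

This holds initially. Assume it holds at the start of a round, and let $S,D$ denote the scores and scales at that moment. Call a vector $S'$ *$\rho$-close* if $|S'_a-S_a|\le\rho D_a$ for all $a$.

By (7), the leading arm has scale $\kappa$, and arms of larger scale are far behind it. So for $\rho\le0.04$, every $\rho$-close vector satisfies
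$$|\max S'-\max S|\le\rho\kappa,\qquad|z_a(S')-z_a(S)|\le2\rho,\qquad\Big|\frac{\Delta_a(S')}{D_a}-z_a(S)\Big|\le0.1 .\tag{8}$$

A probe moves $S_a$ by at most $1/w_a\le0.01D_a$. Any noise value divided by $w_a$ is also at most $0.01D_a$ in absolute value. Hence the vector $\tilde S$ in step 2 and the score vector at the end of the round are both $0.02$-close. There are three cases.

- If $a$ keeps its scale, its final $z_a$ is within $0.08$ of $\tilde z_a$, so it satisfies (7).
- If $a$ doubles its scale, then $z_a(S)\in[7.96,8.1]$. Its final $z_a$, in the new scale, lies in $[3.9,4.1]$.
- If $a$ halves its scale, then $z_a(S)\in[0.9,1.04]$. Its final $z_a$, in the new scale, lies in $[1.7,2.2]$.

This proves (7).

Next we bound the scales. An epoch with $D_a>\kappa$ begins with $z_a\le4.1$, and it can end in a doubling only after $z_a\ge7.9$. Within an epoch $S_a$ never decreases, and $\max S$ rises by at most $0.02\kappa$ per round. Such a doubling therefore requires $3.8D_a\le0.02\kappa T$. It follows that always
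$$D_a\le\kappa T.\tag{9}$$

Finally, at any score vector,
$$\Delta_a\ge D_a/2\quad\Longrightarrow\quad p_a=e^{-\eta\Delta_a}\le K^{-50D_a/\kappa}\le w_a .\tag{10}$$

### 4.3 The potential argument

The state $(S,D)$ is driven only by the probes and by the noises $Z'$ and $\xi$. It does not depend on $Z$, because gains from non-probe rounds are discarded. So, given the history of states, the current vector $(Z_a)_a$ always has the same product law. Define
$$\bar\Psi(S,D)=\mathbb E_Z\,\Psi_D(S+Z/w),$$
with $Z$ drawn from that law and the division taken coordinatewise. The conditional expected gain in round $t$ equals $\mathbb E_Z\langle\nabla\Psi_D(S+Z/w),g_t\rangle$.

We bound the change of $\bar\Psi$ in each step, holding the integration variable $Z$ fixed. Every vector considered below is $0.04$-close, so (8) applies.

**Step 1 raises $\bar\Psi$ in expectation by at most the expected gain plus $30\eta K$.** Differentiating (6) gives
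$$\partial_b^2\Psi_D=\Big(1-\sum_au_a\Big)\eta p_b(1-p_b)+\sum_a\frac{B}{D_a^2}\,\phi''\Big(\frac{\Delta_a}{D_a}\Big)\big(p_b-\mathbf 1[a=b]\big)^2\le2\eta p_b+\frac{18w_b}{\kappa},$$
where we used $18KB/\kappa^2\le\eta$.

With probability $w_b$, coordinate $b$ moves by $g_t(b)/w_b$. The expected first-order change is therefore $\langle\nabla\Psi_D,g_t\rangle$.

Let $p_b^*$ be the largest value of $p_b$ along this move. If $D_b=\kappa$, then $1/w_b=10K\le1/\eta$, so $p_b^*$ is at most $e$ times the starting value of $p_b$. If $D_b>\kappa$, then $p_b^*\le w_b$ by (7), (8) and (10). The expected Taylor remainder is thus at most
$$\sum_b\frac1{2w_b}\Big(2\eta p_b^*+\frac{18w_b}\kappa\Big)\le\eta(10eK+K)+\frac{9K}\kappa\le30\eta K .$$

**Step 2 does not raise $\bar\Psi$.** Treat the rescaled arms one at a time. For arm $a$, let $D_a,w_a$ denote the old values. First change the scale in the formula for $\Psi$, keeping its argument fixed. Put $z=\Delta_a/D_a$.

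- For a doubling, $z\in[7.8,8.2]$. The change is $B[\phi(z/2)-\phi(z)-6]=B(z/2-6)\le-1.9B$.
- For a halving, $z\in[0.8,1.2]$. The change is $B[\phi(2z)-\phi(z)+6]=B(6-10z)\le-2B$.

Then move coordinate $a$ of the argument by $\xi/w_a+Z_a(1/w_a^{\rm new}-1/w_a)$. This has absolute value at most $0.02D_a$. Along the move, (6) and (10) give
$$0\le\partial_a\Psi\le p_a+10w_a^{\rm new}\le21w_a .$$
The move therefore adds at most $0.42B$, and the net change is negative.

**Conclusion.** Summing over rounds,
$$\mathbb E\sum_tg_t(a_t)\ge\mathbb E\,\bar\Psi_{\rm final}-\bar\Psi_{\rm initial}-30\eta KT .$$
We have $\bar\Psi_{\rm initial}\le0.02\kappa$. By (7)–(9), $\bar\Psi_{\rm final}\ge\max S-O(\kappa\log T)$.

The probe increment of $S_a$ in round $t$ has conditional mean $g_t(a)$, and each $\xi$ has conditional mean zero. Hence the final scores satisfy $\mathbb ES_a=G_T(a)$. The regret is therefore
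$$O\Big(\kappa\log T+\frac{KT\log K}{\kappa}\Big),$$
which is the bound of Theorem 2. ∎

## 5. Proof of Theorem 3

**Sealed bids.** Run Theorem 1 on $\Pi$ with gains $g_t(\pi)=\pi(x_t)\mathbf 1[b_t\ge\pi(x_t)]$. In each round, independently with probability $\rho$, replace the learner's policy by a constant price drawn uniformly from $\{(j-\frac12)/K:1\le j\le K\}$.

Lying never helps in the current round. Moreover, at least one of these $K$ prices lies strictly between a false bid and the value, and it is at least $1/(2K)$ from the value. So a lie lowers the expected current surplus by at least $c=\rho/(2K^2)$.

**Posted prices.** Run Theorem 2 with arm $a\in[K]$ posting the price $a/K-\delta$, where $0<\delta\le1/(2K)$. The gain is the revenue. Every such price is at least $\delta$ from every value. So an untruthful decision lowers the current surplus by at least $c=\delta$.

In both cases, take $\varepsilon=c/(4k)$.

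**Incentives.** Fix a buyer, any strategy $\sigma$ for her, and any strategies for the others. Let $\sigma^t$ follow $\sigma$ before round $t$ and be truthful from round $t$ on. Then $\sigma^1$ is truthful and $\sigma^{T+1}=\sigma$. We compare $\sigma^t$ with $\sigma^{t+1}$.

Condition on the environment and on all buyers' signals and random coins. We may assume round $t$ belongs to our buyer, since otherwise the two strategies coincide.

Let $y$ be the seller's whole sequence of policies or prices. Every buyer's actions are now deterministic, non-anticipating functions of $y$. Other buyers do not see our buyer's actions, and she is truthful after round $t$ under both strategies. So these functions agree under $\sigma^t$ and $\sigma^{t+1}$, except in round $t$.

The probability of $y$ in the game equals the probability that the seller outputs $y$ on the *fixed* input sequence that these functions assign to $y$. (For posted prices, fill in the unobserved gains with zeros.) The two input sequences differ only in round $t$. By privacy,
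$$\Pr_{\sigma^{t+1}}[y]\le e^{\varepsilon}\Pr_{\sigma^t}[y].$$

Let $E_t$ be the event that $\sigma$ prescribes an untruthful action in round $t$. It is determined before that action is taken. So it has the same probability under $\sigma$, $\sigma^t$ and $\sigma^{t+1}$. For $y\notin E_t$, the two probabilities above are equal.

Her utility after round $t$ is the same function of $y$ under both strategies, and it lies in $[0,k\omega_t]$. Playing $\sigma^{t+1}$ instead of $\sigma^t$ therefore gains at most
$$(e^\varepsilon-1)k\omega_t\Pr[E_t]\le\tfrac c2\,\omega_t\Pr[E_t]$$
in later rounds. It loses at least $c\,\omega_t\Pr[E_t]$ in round $t$, and it changes nothing earlier.

Sum over $t$ and remove the conditioning. Truthfulness beats $\sigma$ by at least $c/2$ times the expected total weight of the rounds in which $\sigma$ is untruthful. This holds whatever the other buyers do. So truthfulness is dominant, and every Nash equilibrium is almost surely truthful.

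**Regret.** Under truthful play the gains are fixed by the environment, so Theorems 1 and 2 apply.

For sealed bids, put $L=\log(|\Pi|T)$. The regret is at most
$$\rho T+O\big(L\sqrt T+kK^2L^7/\rho\big).$$
Take $\rho=\min\{1,KL^{3.5}\sqrt{k/T}\}$. This gives (a), which is trivial when $\rho=1$.

For posted prices, some best fixed price has the form $a/K$, and arm $a$ sells to the same buyers. The regret is at most
$$\delta T+O\big(\sqrt{KT}\log T+kK\log^3T/\delta\big).$$
Take $\delta=\frac12\sqrt{kK/T}$, which is at most $1/(2K)$ when $T\ge kK^3$. This gives (b). ∎

## 6. Proof of Theorem 4

### Part (a)

We use the standard imitation argument, as in [ARS13]. Take $n=\lfloor T/k\rfloor$ undiscounted buyers, each present for $k$ consecutive rounds. Each has a constant value, known only to her, which is $1/2$ or $1$ independently with equal probability. Leftover rounds go to buyers of value 0, who pay nothing in equilibrium.

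Fix an equilibrium and a buyer. Let $X$ be her expected number of purchases when her value is $1/2$. Let $P_{1/2}$ and $P_1$ be her expected payments at the two values.

She can guarantee nonnegative utility, so $P_{1/2}\le X/2$. At value 1 she can imitate value $1/2$, so $k-P_1\ge X-P_{1/2}$. Together these give $P_1+P_{1/2}\le k$. The seller's expected revenue is thus at most $kn/2$.

The better of the prices $1/2$ and $1$ earns $k\max\{n/2,\mathrm{Bin}(n,\frac12)\}$. Its expectation is $kn/2+\Omega(k\sqrt n)$, so the regret is $\Omega(\sqrt{kT})$. ∎

### Part (b)

Let $R$ be the seller's worst-case regret under truthful play. Put $\lambda=\frac18\sqrt{kK/T}\le1/(8K)$. If $R>\lambda T/64$ we are done, so assume otherwise.

**Distributions.** We perturb a nearly equal-revenue distribution, as in [KL03]. Define $\mathcal D_0$ on $\Theta$ by
$$\Pr[\theta\ge\tfrac12]=1,\qquad\Pr[\theta\ge v]=(\tfrac12-\lambda)/v\quad\text{for grid points }v>\tfrac12 .$$
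For a grid point $v>3/4$, obtain $\mathcal D_v$ by moving mass $2\lambda/v\le3\lambda$ from $v-1/K$ to $v$. That much mass is available because $\lambda\le1/(8K)$.

Under $\mathcal D_0$, the price $1/2$ is optimal and earns $1/2$, while every higher price earns at most $\frac12-\lambda$. Under $\mathcal D_v$, the price $v$ is optimal and earns $\frac12+\lambda$, while every price up to $3/4$ earns at most $1/2$.

**Some lie is cheap.** For values drawn i.i.d. from $\mathcal D_0$, let
$$c_t(v)=\mathbb E\big[(v-p_t)\,\mathbf 1[v-1/K<p_t\le v]\big].$$
This is the expected immediate cost to a buyer of value $v$ of acting as if her value were $v-1/K$.

For $v>3/4$, a price $p\in(v-1/K,v]$ loses at least $(v-p)/4$ against the price $1/2$. Hence $\sum_{v>3/4}\sum_tc_t(v)\le4R$. There are $K/4$ such grid points, so we can fix one with
$$\sum_tc_t(v)\le16R/K.\tag{11}$$

**Buyers do much better under $\mathcal D_0$.** Let $U_0$ and $U_v$ be the expected total surplus $\mathbb E\sum_t(\theta_t-p_t)^+$ under the two i.i.d. distributions. Let $s(p)=\mathbb E_{\mathcal D_0}(\theta-p)^+$.

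Under $\mathcal D_0$, the expected number of prices above $1/2$ is at most $R/\lambda\le T/64$. Under $\mathcal D_v$, the same bound holds for the number of prices up to $3/4$. Therefore
$$U_0\ge T\,s(\tfrac12)-T/64,\qquad U_v\le T\big(s(\tfrac34)+3\lambda/K\big)+T/64 .$$
We have $s(\frac12)-s(\frac34)\ge\frac14\Pr_{\mathcal D_0}[\theta\ge\frac34]\ge\frac18$ and $3\lambda/K\le\frac1{32}$. Hence
$$U_0-U_v\ge T/16.\tag{12}$$

**Truthfulness limits the influence of each round.** Fix a value sequence with $\theta_t=v$. Split the later rounds into at most $2T/k$ groups of size at most $k$.

For each group, consider the environment in which the buyer of round $t$ returns, undiscounted, in exactly the rounds of that group. All other buyers appear once. The seller cannot distinguish these environments, and in each of them it is unprofitable to act as $v-1/K$ in round $t$.

Summing over the groups, we find that lowering $\theta_t$ to $v-1/K$ raises the total expected later surplus by at most $2T/k$ times the immediate cost of that lie. It does not raise the surplus in rounds up to $t$.

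Now pass from $\mathcal D_v$ to $\mathcal D_0$ one round at a time, in the order $t=1,\dots,T$. At step $t$, all earlier values are already drawn from $\mathcal D_0$. The step lowers $\theta_t$ from $v$ to $v-1/K$ with probability at most $3\lambda$, independently of the other rounds. So it raises the expected surplus by at most $3\lambda(2T/k)\,c_t(v)$.

By (11) and (12),
$$\frac T{16}\le U_0-U_v\le\frac{96\,\lambda TR}{kK}.$$
Thus $R\ge kK/(1536\lambda)=\sqrt{kKT}/192$. ∎

## References

- [AB22] A. Azize, D. Basu. When privacy meets partial information: a refined analysis of differentially private bandits. NeurIPS 2022.
- [AFKT23a] H. Asi, V. Feldman, T. Koren, K. Talwar. Private online prediction from experts: separations and faster rates. COLT 2023.
- [AFKT23b] H. Asi, V. Feldman, T. Koren, K. Talwar. Near-optimal algorithms for private online optimization in the realizable regime. ICML 2023.
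- [AKLT24] H. Asi, T. Koren, D. Liu, K. Talwar. Private online learning via lazy algorithms. arXiv:2406.03620.
- [AL99] N. Abe, P. Long. Associative reinforcement learning using linear probabilistic concepts. ICML 1999.
- [ALNS17] A. Agarwal, H. Luo, B. Neyshabur, R. Schapire. Corralling a band of bandit algorithms. COLT 2017.
- [ARS13] K. Amin, A. Rostamizadeh, U. Syed. Learning prices for repeated auctions with strategic buyers. NeurIPS 2013.
- [ART25] H. Asi, V. Raman, K. Talwar. Faster rates for private adversarial bandits. arXiv:2505.21790.
- [AS17] N. Agarwal, K. Singh. The price of differential privacy for online learning. ICML 2017.
- [CSS11] T.-H. H. Chan, E. Shi, D. Song. Private and continual release of statistics. ACM TISSEC, 2011.
- [DNPR10] C. Dwork, M. Naor, T. Pitassi, G. Rothblum. Differential privacy under continual observation. STOC 2010.
- [DR14] C. Dwork, A. Roth. *The Algorithmic Foundations of Differential Privacy.* 2014.
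- [HK24] J. S. Huh, K. Kandasamy. Nash incentive-compatible online mechanism learning via weakly differentially private online learning. ICML 2024.
- [HK25] J. S. Huh, K. Kandasamy. Strategy-robust online learning in contextual pricing. arXiv:2511.19842.
- [HW98] M. Herbster, M. Warmuth. Tracking the best expert. Machine Learning, 1998.
- [KL03] R. Kleinberg, T. Leighton. The value of knowing a demand curve. FOCS 2003.
- [LHW18] J. Liu, Z. Huang, X. Wang. Learning optimal reserve price against non-myopic bidders. NeurIPS 2018.
- [LY26] B. Li, P. Ye. Private online prediction from experts with small losses. arXiv:2610.29575.
- [NST12] K. Nissim, R. Smorodinsky, M. Tennenholtz. Approximately optimal mechanism design via differential privacy. ITCS 2012.
- [P90] W. Pugh. Skip lists: a probabilistic alternative to balanced trees. CACM, 1990.
- [PZ23] B. Peng, F. Zhang. Online prediction in sub-linear space. SODA 2023.
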